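\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newcommand{\F}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\subjclass[2020]{46B03; 46B20; 46B85; 51F30}
\keywords{Lipschitz-free space, injective Banach space, stochastic embedding, metric tree}

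\begin{document}

\title[Lipschitz-free spaces isomorphic to $\ell_1$ or $L_1$]{Lipschitz-free spaces isomorphic to $\ell_1$ or $L_1$ and stochastic embeddings into trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz space $\Lip_0(\MM)$ is injective if and only if the finite subsets of the metric space $\MM$ embed stochastically into trees with uniformly bounded distortion, and that the two constants involved are polynomially equivalent. This gives a purely metric description of the complete separable metric spaces whose Lipschitz-free space is isomorphic to $\ell_1$, and of those whose Lipschitz-free space is isomorphic to $L_1$. It also shows that, up to isomorphism, no other infinite-dimensional separable $\mathcal L_1$-space is a Lipschitz-free space.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Every pointed metric space $(\MM,d,0)$ gives rise to two Banach spaces: the space $\Lip_0(\MM)$ of real Lipschitz functions that vanish at $0$, and its predual, the Lipschitz-free space $\F(\MM)$. Much of the geometry of $\MM$ is lost when these spaces are regarded up to linear isomorphism. For instance, Albiac, Ansorena, C\'uth and Doucha \cite{AACD} proved that every Lipschitz-free space is isomorphic to the free space over a bounded metric space. A central task of the theory is to find out which metric properties survive. The first case to consider is that of the two classical free spaces, $\F(\mathbb N)=\ell_1$ and $\F(\Rea)=L_1$. For which $\MM$ is $\F(\MM)$ isomorphic to one of them?

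The isometric problem was solved by Godard \cite{Godard}: $\F(\MM)$ embeds isometrically into an $L_1$-space exactly when $\MM$ is a subset of an $\Rea$-tree. On the isomorphic side there are many examples and many obstructions. The examples include quasiconformal trees \cite{FG}, snowflakes of compact spaces of finite Nagata dimension, and hyperbolic groups \cite{Gartland}. Obstructions have been found for planar grids \cite{NS}, diamond graphs \cite{DKO,BGS}, and products of an interval with a Cantor set \cite{KK}. The main general source of examples is the following notion, which goes back to Bartal \cite{Bartal}.

For a finite metric space $(\NN,d)$, let $\tau(\NN)$ be the infimum of the constants $K$ for which there is a random weighted tree containing $\NN$ whose metric $d_T$ satisfies
\[
d(x,y)\le d_T(x,y)\ \text{ always},\qquad \EE\, d_T(x,y)\le K\,d(x,y),\qquad x,y\in\NN.
\]
For an arbitrary metric space $\MM$, let $\tau(\MM)$ be the supremum of $\tau(\NN)$ over the finite subsets $\NN$ of $\MM$. We say that $\MM$ \emph{embeds stochastically into trees} if $\tau(\MM)<\infty$. It has been known since \cite{Charikar} that such embeddings yield embeddings of free spaces into $L_1$, and Gartland \cite{Gartland} proved that proper metric spaces which embed stochastically into $\Rea$-trees have free spaces isomorphic to $L_1$-spaces.

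Our first main result is the converse. Write $\lambda(\MM)\in[1,\infty]$ for the injectivity constant of $\Lip_0(\MM)$.

\begin{thmx}\label{thm:A}
There is a universal constant $C$ such that, for every metric space $\MM$ with at least two points,
\[
C^{-1}\lambda(\MM)\le \tau(\MM)\le C\,\lambda(\MM)^3\log\big(2\lambda(\MM)\big).
\]
In particular, $\Lip_0(\MM)$ is injective if and only if $\MM$ embeds stochastically into trees.
\end{thmx}

The left-hand inequality follows from the known ideas just mentioned, and the new content is the right-hand one. It needs no assumption of separability, properness or finite dimension. We are not aware of an earlier result that produces trees from the isomorphic structure of a general Lipschitz space. The closest work in spirit is that of Munagala, Sankar and Taylor \cite{MST}, who round a linear program to obtain nearly optimal stochastic embeddings into \emph{ultrametrics}. Ultrametrics do not suffice here, since the real line has no such embedding with finite distortion.

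Our second main result answers the question above. Recall that a complete metric space is \emph{purely $1$-unrectifiable} if it contains no bi-Lipschitz copy of a compact subset of $\Rea$ of positive measure.

\begin{thmx}\label{thm:B}
For an infinite complete separable metric space $\MM$ the following are equivalent.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item\label{B1} $\MM$ embeds stochastically into trees.
\item\label{B2} $\F(\MM)$ is isomorphic to $\ell_1$ or to $L_1$.
\item\label{B3} $\Lip_0(\MM)$ is isomorphic to $\ell_\infty$.
\item\label{B4} $\F(\MM)$ is an $\mathcal L_1$-space.
\end{enumerate}
If they hold, then $\F(\MM)\simeq\ell_1$ when $\MM$ is purely $1$-unrectifiable, and $\F(\MM)\simeq L_1$ otherwise.
\end{thmx}

Among general Banach spaces, conditions \ref{B2} and \ref{B4} are far apart: there are continuum many separable $\mathcal L_1$-spaces \cite{JL}, and it is a classical problem whether $\ell_1$ and $L_1$ are the only infinite-dimensional complemented subspaces of $L_1$. Note also that free spaces need not be complemented in their biduals, even over $\ell_1$ \cite{CK}.

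The paper is organized as follows. In Section~\ref{sec:cuts} we turn a projection onto $\Lip_0(\MM)$ into a weighted family of cuts, each of which is marked with a point. Section~\ref{sec:diam} is the core of the proof. There we use these cuts to build a random tree in which the path between two points has small expected \emph{diameter}. The difficulty is that the usual scale-by-scale constructions lose a constant at every scale. We avoid this loss by reconnecting the two sides of each cut at its marked point. In Section~\ref{sec:length} we show that control of diameters can always be upgraded to control of lengths. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:main}, and Section~\ref{sec:appl} contains some applications and two questions that we leave open.

\subsection{Terminology}
All Banach spaces are real, and $L_1=L_1[0,1]$. The injectivity constant of a Banach space $X$ is the infimum of those $\lambda$ such that every operator $T$ from a subspace of any Banach space into $X$ extends to the whole space with norm at most $\lambda\|T\|$. A Banach space is an $\mathcal L_1$-space if and only if its dual is injective \cite{LR}.

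We denote by $\delta\colon\MM\to\F(\MM)$ the canonical isometry and by $B(x,r)$ the closed ball. If $0\in\NN\subset\MM$, we regard $\F(\NN)$ as a subspace of $\F(\MM)$. Changing the base point does not affect these spaces up to isometry. We refer to \cite{Weaver} for these facts. The letter $C$ stands for a universal constant whose value may change from line to line.

\section{From projections to marked cuts}\label{sec:cuts}
\noindent
In this section we isolate the only consequence of injectivity that will be used later. It is stated in Proposition~\ref{prop:system}.

\begin{Definition}
Let $(\NN,d)$ be a finite metric space. A \emph{marked cut} is a pair $m=(S,p_m)$ with $\emptyset\ne S\subsetneq\NN$ and $p_m\in\NN$. Its \emph{sides} are $S$ and $\NN\setminus S$. A set \emph{separates} two points if it contains exactly one of them, and $\Sigma(x,y)$ denotes the set of marked cuts whose sides separate $x$ and $y$.

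A \emph{$D$-system} on $\NN$ is a finite nonnegative measure $\mu$ on the set of marked cuts such that, for all distinct $x,y\in\NN$,
\begin{align}
\mu(\Sigma(x,y))&\le D\,d(x,y),\label{eq:C1}\\
\mu\big(\{m\in\Sigma(x,y)\colon d(x,p_m)\le t\}\big)&\ge t,\qquad 0<t\le d(x,y).\label{eq:C2}
\end{align}
\end{Definition}

These conditions force $D\ge1$, and they are preserved if $d$ and $\mu$ are divided by the same number.

Let $\Gamma=\{(a,b)\in\MM^2\colon a\ne b\}$, and let $Q\colon\ell_1(\Gamma)\to\F(\MM)$ send the unit vector indexed by $(a,b)$ to $(\delta(a)-\delta(b))/d(a,b)$. Its adjoint is an isometric embedding, so $Q$ is a quotient map.

\begin{Lemma}\label{lem:lift}
Suppose that $\lambda=\lambda(\MM)<\infty$, and let $E$ be a finite-dimensional subspace of $\F(\MM)$. There is an operator $A\colon E\to\ell_1(\Gamma)$ with $\|A\|\le2\lambda$ such that $QA$ is the inclusion map.
\end{Lemma}

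\begin{proof}
There is $P\colon\ell_\infty(\Gamma)\to\Lip_0(\MM)$ with $PQ^*=\mathrm{Id}$ and $\|P\|<2\lambda$. Then $Q^{**}P^*=\mathrm{Id}$. By the principle of local reflexivity, $P^*|_E$ is the pointwise weak$^*$ limit of a net of operators $A_i\colon E\to\ell_1(\Gamma)$ with $\|A_i\|\le\|P\|$. The operators $QA_i$ converge pointwise weakly to the inclusion map. Since $E$ is finite-dimensional, suitable convex combinations converge to it in norm. As $Q$ is onto, the remaining error can be lifted to an operator of arbitrarily small norm and subtracted.
\end{proof}

\begin{Proposition}\label{prop:system}
If $\lambda=\lambda(\MM)<\infty$, then every finite subset $\NN$ of $\MM$ with at least two points carries an $8\lambda$-system.
\end{Proposition}

\begin{proof}
Take the base point in $\NN$ and apply Lemma~\ref{lem:lift} to $E=\F(\NN)$. For $\gamma\in\Gamma$ and $x\in\NN$, let $f_\gamma(x)$ be the $\gamma$-coordinate of $A\delta(x)$. For $x,y\in\NN$ and every Lipschitz function $g$ on $\MM$ we have
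\begin{gather}
\sum_{\gamma\in\Gamma}|f_\gamma(x)-f_\gamma(y)|\le2\lambda\,d(x,y),\label{eq:f1}\\
g(x)-g(y)=\sum_{\gamma=(a,b)\in\Gamma}\big(f_\gamma(x)-f_\gamma(y)\big)\frac{g(a)-g(b)}{d(a,b)}.\label{eq:f2}
\end{gather}
For $\emptyset\neq S\subsetneq\NN$, let $w_\gamma(S)$ be the Lebesgue measure of the set of $t\in\Rea$ such that $\{f_\gamma>t\}=S$. The sum of $w_\gamma(S)$ over the sets $S$ that separate $x$ and $y$ equals $|f_\gamma(x)-f_\gamma(y)|$. Let $r\colon\MM\to\NN$ assign to each point a nearest point of $\NN$, and put
\[
\mu(S,p)=2\sum_{\gamma=(a,b)\in\Gamma}w_\gamma(S)\big(\Ind_{\{r(a)=p\}}+\Ind_{\{r(b)=p\}}\big).
\]
By \eqref{eq:f1}, condition \eqref{eq:C1} holds with $D=8\lambda$.

Let $0<t\le d(x,y)$ and apply \eqref{eq:f2} to $g=\max\{0,t/2-d(x,\cdot)\}$. We find that the sum of $|f_\gamma(x)-f_\gamma(y)|$ over the pairs $\gamma$ having an entry in $B(x,t/2)$ is at least $t/2$. Since $r$ maps $B(x,t/2)$ into $B(x,t)$, this gives \eqref{eq:C2}.
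\end{proof}

\section{Random trees whose paths have small diameter}\label{sec:diam}
\noindent
Throughout this section, $(\NN,d)$ is a finite metric space with a $D$-system $\mu$. Our goal is Theorem~\ref{thm:diam}. Whenever a pair $x,y$ is under consideration and $m$ is a marked cut, we write
\[
t_m=d(x,p_m)+d(p_m,y).
\]

\subsection{Labelled trees and splittings}
A \emph{tree over} a set $Z\subset\NN$ is a finite tree whose vertices are labelled by points of $\NN$, together with a choice, for each $z\in Z$, of a vertex with label $z$. Labels may be repeated. For $x,y\in Z$ we denote by $\Delta(x,y)$ the diameter of the set of labels on the path between the chosen vertices of $x$ and $y$.

Let $Z,Q\subset\NN$. To \emph{split $Z$ along $Q$} is to replace it by the two \emph{cells}
\[
Z_0=Z\setminus Q,\qquad Z_1=Z\cap Q.
\]
Empty cells are discarded. A splitting may have a \emph{portal} $p\in\NN$, in which case $p$ is added to both cells. In either case, a point $z\in Z$ is said to \emph{go to} $Z_1$ if $z\in Q$, and to $Z_0$ otherwise.

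Trees over $Z_0$ and $Z_1$ combine into a tree over $Z$. We add an edge between the two chosen vertices of the portal, or between any two vertices if there is no portal. The chosen vertex of $z\in Z$ is taken from the cell to which $z$ goes. If $Q$ separates $x$ and $y$ and there is a portal $p$, then
\begin{equation}\label{eq:portal}
\Delta(x,y)\le\Delta(x,p)+\Delta(p,y),
\end{equation}
where the two terms on the right are computed in the cells of $x$ and of $y$, respectively.

After finitely many successive splittings, trees over the final cells combine in this way into a tree over $Z$. Recursive decompositions joined at portals are familiar from the construction of low-stretch spanning trees; see \cite{EEST}.

\subsection{Carving out a small ball}
In this subsection and the next one we fix $o\in\NN$ and work at scale $1$. Let $\Sigma'$ be the set of marked cuts with $p_m\in B(o,2)$, and put
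\[
\Sigma'(x,y)=\Sigma'\cap\Sigma(x,y),\qquad \rho(x,y)=\mu(\Sigma'(x,y)).
\]
Then $\rho$ is a pseudometric. By \eqref{eq:C1} and \eqref{eq:C2},
\begin{equation}\label{eq:rho}
\rho\le Dd,\qquad \rho(u,x)\ge\min\{1,d(u,x)\}\quad\text{for }u\in\NN,\ x\in B(o,1).
\end{equation}

The next lemma cuts off, with certainty, all the points that are far from a given point $u$. To do so it needs some sets that do not come from marked cuts. The essential feature is the factor $\min\{1,Dt_m\}$ in \ref{car3}, which will make their cost summable over all scales.

\begin{Lemma}\label{lem:carve}
There is a universal constant $\kappa\in(0,1/8]$ with the following property. For every $u\in\NN$ there is a random finite sequence $(Q_i)$ of subsets of $\NN$, some of which \emph{carry} an element of $\Sigma'$, such that:
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item\label{car1} If $Q_i$ carries $m$, then $Q_i$ is the side of $m$ not containing $u$, and $\rho(u,p_m)\le1/4$. The probability that some $Q_i$ carries a given $m$ is at most $C\mu(m)$.
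\item\label{car2} Every $x\notin\bigcup_iQ_i$ satisfies $\rho(u,x)\le1/4$. If $\rho(u,x)\le\kappa$, then $x\notin\bigcup_iQ_i$ with probability at least $1/2$.
\item\label{car3} For $x,y\in\NN$, the probability that the first $Q_i$ meeting $\{x,y\}$ separates $x$ and $y$ and carries nothing is at most
\[
C\sum_{m\in\Sigma'(x,y)}\mu(m)\min\{1,Dt_m\}.
\]
\item\label{car4} For $x\in\NN$ and $m\in\Sigma'$, the probability that some $Q_i$ carries $m$ and a later set of the sequence separates $x$ and $p_m$ is at most $C\mu(m)\rho(x,p_m)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\Phi=\rho(u,\cdot)$. For $j\ge1$ let
\[
\theta_j=\tfrac14(1-2^{-j}),\qquad \ell_j=\theta_{j+1}-\theta_j=2^{-j-3}.
\]
Let $\psi_j$ be the symmetric tent function of height $1$ supported on $[\theta_j,\theta_{j+1}]$, and let $\Psi_j(t)=\int_0^t\psi_j$. Thus $\psi_j$ is $2/\ell_j$-Lipschitz and has integral $\ell_j/2$. Choose $J$ such that $\Phi$ takes no value in $(\theta_J,1/4)$.

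The sequence is produced in stages $j=1,\dots,J$. Let $Y_j$ be the set of points that belong to none of the sets produced before stage $j$, and let $\GG_j$ be the $\sigma$-algebra generated by the choices made before that stage. Define
\[
w_j(m)=\psi_j(\Phi(p_m))\Ind_{Y_j}(p_m),\qquad
h_j(x)=\Psi_j(\Phi(x))-\sum_{m\in\Sigma'(u,x)}\mu(m)w_j(m).
\]
Stage $j$ consists of two steps, in which all choices are independent given $\GG_j$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Choose $U_j$ uniformly in $(0,\ell_j/4)$ and append the set $\{x\in Y_j\colon h_j(x)>U_j\}$. It carries nothing.
\item Select each $m\in\Sigma'$ with probability $1-\exp(-12\mu(m)w_j(m)/\ell_j)$. For the selected $m$, in a fixed order, append the side of $m$ not containing $u$. It carries $m$.
\end{enumerate}
Note that the set in (a) contains only points with $\Phi(x)>\theta_j$.

\emph{Far points are removed quickly.} Let $x\in Y_j$ and $\Phi(x)\ge\theta_{j+1}$, so that $\Psi_j(\Phi(x))=\ell_j/2$. Either $h_j(x)\ge\ell_j/4$, and then $x$ is removed in step (a), or the sum in the definition of $h_j(x)$ exceeds $\ell_j/4$, and then $x$ survives step (b) with probability at most $q:=e^{-3}$. Therefore
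\begin{equation}\label{eq:survive}
\PP(x\in Y_j\mid\GG_i)\le q^{j-i}\,\Ind_{Y_i}(x)\qquad\text{if }\Phi(x)\ge\theta_j\text{ and }i\le j.
\end{equation}
We will use that $4q<1$.

\emph{The variation of $h_j$.} The symmetric difference of $\Sigma'(u,x)$ and $\Sigma'(u,y)$ is $\Sigma'(x,y)$. For $m$ in this set, put $\varepsilon_m=1$ if $m\in\Sigma'(u,x)$ and $\varepsilon_m=-1$ otherwise. Then $\Phi(x)-\Phi(y)=\sum_m\varepsilon_m\mu(m)$. By the mean value theorem there is a deterministic number $\xi_j$ between $\Phi(x)$ and $\Phi(y)$ such that
\begin{equation}\label{eq:cancel}
h_j(x)-h_j(y)=\sum_{m\in\Sigma'(x,y)}\varepsilon_m\mu(m)\big(\psi_j(\xi_j)-w_j(m)\big).
\end{equation}
In particular, $|h_j(x)-h_j(y)|\le\rho(x,y)$. Adding the contributions of steps (a) and (b), we obtain that, on the event $\{x,y\in Y_j\}$,
\begin{equation}\label{eq:stage}
\PP(Y_{j+1}\text{ separates }x\text{ and }y\mid\GG_j)\le\frac{16}{\ell_j}\,\rho(x,y).
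\end{equation}

\emph{Proof of \ref{car1}.} A marked cut $m$ can be selected only at the stage $j$ for which $\theta_j<\Phi(p_m)<\theta_{j+1}$, and only if $p_m\in Y_j$. By \eqref{eq:survive}, it is selected with probability at most
\begin{equation}\label{eq:select}
\frac{12}{\ell_j}\,q^{j-1}\mu(m)\le C(2q)^j\mu(m).
\end{equation}

\emph{Proof of \ref{car2}.} We have $w_J=0$, so every $x\in Y_J$ with $\Phi(x)\ge1/4$ is removed in step (a) of stage $J$. If $\Phi(x)\le\theta_1=1/8$, then $x$ is never removed in a step (a). By \ref{car1}, it is removed in a step (b) with probability at most $C\Phi(x)$, which is at most $1/2$ when $\Phi(x)\le\kappa$ and $\kappa$ is small enough.

\emph{Proof of \ref{car3}.} We may assume that $\Phi(x)\ge\Phi(y)$. The event can occur at stage $j$ only if $\Phi(x)>\theta_j$, both points lie in $Y_j$, and $U_j$ lies between $h_j(x)$ and $h_j(y)$. By \eqref{eq:cancel}, its probability is at most
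\begin{equation}\label{eq:bad}
\sum_{j\colon\theta_j<\Phi(x)}\frac4{\ell_j}\sum_{m\in\Sigma'(x,y)}\mu(m)\,e_j(m),
\end{equation}
where $e_j(m)=\EE\big[\Ind_{Y_j}(x)\,|\psi_j(\xi_j)-w_j(m)|\big]$. By \eqref{eq:survive} we have $e_j(m)\le q^{j-1}$. Since $|\xi_j-\Phi(p_m)|\le Dt_m$, we also have
\[
e_j(m)\le q^{j-1}\frac{2}{\ell_j}Dt_m+\PP(x\in Y_j,\ p_m\notin Y_j).
\]
In the last event there is $i<j$ such that $x$ and $p_m$ lie in $Y_i$, the set $Y_{i+1}$ separates them, and $x$ survives until stage $j$. By \eqref{eq:survive} and \eqref{eq:stage}, its probability is at most
\[
\sum_{i<j}q^{i-1}\cdot\frac{16}{\ell_i}\rho(x,p_m)\cdot q^{j-i-1}\le C(2q)^jDt_m.
\]
Hence $e_j(m)\le C(2q)^j\min\{1,Dt_m\}$. We insert this in \eqref{eq:bad} and use that $\sum_j(4q)^j<\infty$.

\emph{Proof of \ref{car4}.} Let $j$ be the stage at which $m$ can be selected, and write $p=p_m$. Given $\GG_j$ and the selection of $m$, the probability that another element of $\Sigma'(x,p)$ is selected at stage $j$ is at most $12\rho(x,p)/\ell_j$.

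Now let $i>j$ and condition on $\GG_{j+1}$. By \eqref{eq:survive}, applied to the marked points, an element of $\Sigma'(x,p)$ is selected at stage $i$ with probability at most $12q^{i-j-1}\rho(x,p)/\ell_i$. The set in step (a) of stage $i$ does not contain $p$, because $\Phi(p)<\theta_i$. It contains $x$ only if $\Phi(x)>\theta_i$, $x\in Y_i$, and
\[
U_i<\Psi_i(\Phi(x))\le\Phi(x)-\theta_i\le\rho(x,p).
\]
This has probability at most $4q^{i-j-1}\rho(x,p)/\ell_i$.

The sum of all these bounds is at most $C2^j\rho(x,p)$. Multiplying by \eqref{eq:select} finishes the proof.
\end{proof}

\subsection{Halving the radius}
From now on, a splitting along a side of $m\in\Sigma'$ has the portal $p_m$ if $p_m\in B(o,1)$, and has no portal otherwise. Splittings along sets that carry nothing have no portal.

Let $A\subset B(o,1)$. To \emph{carve $A$ around $u$}, we take the sequence of Lemma~\ref{lem:carve}, split $A$ along $Q_1$, put the cell $A_1$ aside, split $A_0$ along $Q_2$, and so on. The cell that remains at the end is the \emph{core}. All the cells are contained in $B(o,1)$. By \eqref{eq:rho} and parts \ref{car1} and \ref{car2} of the lemma, the core is contained in $B(u,1/4)$. By parts \ref{car1} and \ref{car3}, two points $x,y\in A$ end in different cells with probability at most $C\rho(x,y)$.

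In the next proof we keep sampling until every point has been served, in the manner of Kleinberg and Tardos \cite{KT}.

\begin{Lemma}\label{lem:halve}
Let $Z\subset B(o,1/2)$. There is a random finite sequence of splittings, starting from $Z$, such that every final cell is contained in $B(o,1)$ and in some ball of radius $1/4$, and such that the following holds for all distinct $x,y\in Z$.

For $m\in\Sigma'(x,y)$, let $E_m$ be the event that $x$ and $y$ are separated by a splitting along a side of $m$ with portal $p_m$, and that each of them then ends in the same final cell as the copy of $p_m$ on its side. Let $F$ be the event that $x$ and $y$ end in different cells and no $E_m$ occurs. Then
\begin{align*}
\PP(E_m)&\le CD^2\mu(m),\\
\PP(F)&\le CD^2\sum_{m\in\Sigma'(x,y)}\mu(m)\min\{1,D^3t_m\}.
\end{align*}
\end{Lemma}

\begin{proof}
Add to $\Sigma'$ a symbol $*$ with $\mu(*)=1$, and put $\Theta=\mu(\Sigma')+1$. At the start, $Z$ is the only cell and it is \emph{active}. In one \emph{round} we treat each active cell $A$ independently, as follows. Choose $a\in\Sigma'\cup\{*\}$ with probability $\mu(a)/\Theta$.
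\begin{itemize}[leftmargin=*]
\item If $a=*$, carve $A$ around $o$.
\item If $a=m\in\Sigma'$, split $A$ along the side of $m$ not containing $o$, and carve the cell $A_1$ around $p_m$.
\end{itemize}
The core of the carving becomes inactive, and all the other cells produced are active. After $n$ rounds, where $n$ will be chosen later, we split the remaining active cells into singletons without portals. The final cells have the required inclusions.

Follow a point $x$ of an active cell. In one round it takes part in a carving with probability at most $(1+\rho(o,x))/\Theta\le2D/\Theta$. We claim that it becomes inactive with probability at least
\[
\beta=\frac{\kappa}{2D\Theta}.
\]
Indeed, if $d(o,x)\le\kappa/D$, consider the choice $a=*$. Otherwise consider the choices $a=m\in\Sigma'(o,x)$ with $d(x,p_m)\le\kappa/D$, whose total weight is at least $\kappa/D$ by \eqref{eq:C2}. For each of these choices, $x$ takes part in a carving around a point $u$ with $\rho(u,x)\le\kappa$, and Lemma~\ref{lem:carve}\ref{car2} applies.

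So the expected number of rounds during which $x$ is active is at most $1/\beta$. This gives the following principle.
\begin{quote}
If an event can occur only while $x$ is active, and in each such round it has conditional probability at most $\eta/\Theta$, then it ever occurs with probability at most $CD\eta$.
\end{quote}
In particular, two points $x',y'$ that lie in the same active cell at the start of some round are separated in that round or a later one with conditional probability at most
\begin{equation}\label{eq:crude}
CD^2\rho(x',y')\le CD^3d(x',y').
\end{equation}

Now let $x,y\in Z$ be distinct. While they lie in the same active cell, a round separates them along a side of a given $m$ with conditional probability at most $(1+2CD)\mu(m)/\Theta$, by Lemma~\ref{lem:carve}\ref{car1}. Hence
\begin{equation}\label{eq:bym}
\PP(x\text{ and }y\text{ are separated along a side of }m)\le CD^2\mu(m).
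\end{equation}
This gives the bound for $\PP(E_m)$. If $F$ occurs, then one of the following four things happens.

\emph{(1) The points are separated along a set that carries nothing, during a carving.} By Lemma~\ref{lem:carve}\ref{car3} and the principle above, this has probability at most $CD^2\sum_m\mu(m)\min\{1,Dt_m\}$.

\emph{(2) They are separated along a side of some $m$ with $p_m\notin B(o,1)$.} For such $m$ we have $t_m\ge1$, and \eqref{eq:bym} gives the desired bound.

\emph{(3) They are separated along a side of some $m$ with portal $p_m$, and during the $n$ rounds one of them is later separated from its copy of $p_m$.} Fix $m$, and suppose first that both separations occur in the same round. If the first one is the splitting given by $a=m$, the second one occurs in the carving that follows; in a given round this has probability at most $(\mu(m)/\Theta)\,CDt_m$. If the first one occurs inside a carving, Lemma~\ref{lem:carve}\ref{car4} gives the bound $(2D/\Theta)\,C\mu(m)Dt_m$. Over all rounds, these cases contribute at most $CD^3\mu(m)t_m$. If the second separation occurs in a later round, \eqref{eq:bym} and \eqref{eq:crude} give the bound $CD^2\mu(m)\cdot D^3t_m$. Since \eqref{eq:bym} also bounds the whole event, the total for this $m$ is at most $CD^2\mu(m)\min\{1,D^3t_m\}$.

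\emph{(4) One of $x$ and $y$ is still active after $n$ rounds.} This has probability at most $2(1-\beta)^n$. The sum in the asserted bound for $\PP(F)$ is positive, because $\rho(x,y)>0$ and $t_m\ge d(x,y)>0$. As there are finitely many pairs, this last contribution is absorbed when $n$ is large.
\end{proof}

\subsection{Construction of the tree}
We now apply Lemma~\ref{lem:halve} at all dyadic scales.

\begin{Theorem}\label{thm:diam}
If a finite metric space $\NN$ carries a $D$-system, then there is a random tree over $\NN$ such that
\[
\EE\,\Delta(x,y)\le CD^3\log(2D)\,d(x,y),\qquad x,y\in\NN.
\]
\end{Theorem}

\begin{proof}
Let $K\ge D^3$ and a universal constant $C_1$ be fixed below. We prove the following by induction on $s\in2^{\mathbb Z}$. For every $o\in\NN$ and every nonempty $Z\subset B(o,s/2)$ there is a random tree over $Z$, with all labels in $B(o,3s)$, such that for distinct $x,y\in Z$
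\begin{equation}\label{eq:ind}
\EE\,\Delta(x,y)\le C_1D^2\sum_{m\in\Sigma(x,y)}\mu(m)\sum_{\substack{\sigma\in2^{\mathbb Z}\\ t_m/5\le\sigma\le s}}\min\Big\{1,\frac{Kt_m}{\sigma}\Big\}.
\end{equation}
The inner sum is at most $\log_2(5K)+3$. Given $C_1$, we can therefore take $K=CD^3\log(2D)$ so that, by \eqref{eq:C1}, inequality \eqref{eq:ind} implies
\begin{equation}\label{eq:K}
\EE\,\Delta(x,y)\le K\,d(x,y).
\end{equation}

For small $s$ the set $Z$ is a singleton and there is nothing to prove. For the inductive step, apply Lemma~\ref{lem:halve} to $d/s$ and $\mu/s$. Each final cell lies in $B(o,s)\cap B(u,s/4)$ for some $u\in\NN$. Given the splittings, take over each final cell the random tree provided by the inductive hypothesis at scale $s/2$, and combine these trees. All the labels lie within $s+s/4+3s/2\le3s$ of $o$. In particular, $\Delta(x,y)\le6s$ always.

We condition on the splittings. If $x$ and $y$ end in the same cell, the expectation of $\Delta(x,y)$ is bounded by the right-hand side of \eqref{eq:ind} with $s/2$ in place of $s$. On $E_m$ it is at most $\min\{6s,Kt_m\}$, by \eqref{eq:portal} and by \eqref{eq:K} at scale $s/2$. On $F$ it is at most $6s$. By Lemma~\ref{lem:halve} and the inequality $K\ge D^3$, the last two cases together contribute at most
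\[
C_1D^2\sum_{\substack{m\in\Sigma(x,y)\\ d(o,p_m)\le2s}}\mu(m)\min\Big\{1,\frac{Kt_m}{s}\Big\}
\]
for a universal constant $C_1$ that does not depend on $K$. Every $m$ in this sum satisfies $t_m\le5s$, so \eqref{eq:ind} follows.

To finish, take $Z=\NN$ and $s$ large.
\end{proof}

\section{From diameters to lengths}\label{sec:length}
\noindent
The paths of the tree just constructed may be much longer than their diameter. In this section we repair this by inserting random shortcuts. The argument does not use marked cuts. It is a probabilistic counterpart, for arbitrary labelled trees, of the theorem of Freeman and Gartland \cite{FG} that free spaces over quasiconformal trees are isomorphic to $L_1$-spaces.

\begin{Proposition}\label{prop:length}
Let $T$ be a finite tree whose vertices are labelled by points of a metric space. Write $d(a,b)$ for the distance between the labels of $a$ and $b$, and $\Delta(a,b)$ for the diameter of the set of labels on the path from $a$ to $b$. Suppose that $d(a,b)\le1$ whenever $a$ and $b$ are adjacent. Then there is a random weighted tree on the same vertices whose metric $d'$ satisfies
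\[
d'(a,b)\ge d(a,b),\qquad \EE\,d'(a,b)\le C\big(\Delta(a,b)+1\big)
\]
for all vertices $a$ and $b$.
\end{Proposition}

\begin{proof}
Choose a root, and write $a\le b$ if $a$ lies on the path from the root to $b$. Intervals such as $(a,b]$ refer to this order, and $v^-$ is the parent of $v$. Put $s_k=4^k$.

\emph{Checkpoints.} We define sets of vertices $\CC_0\supset\CC_1\supset\cdots$, all containing the root. For $v$ other than the root, $c_k(v)$ denotes the last element of $\CC_k$ strictly before $v$. Let $\CC_0$ consist of all the vertices. For $k\ge1$, proceeding away from the root, put $v$ in $\CC_k$ if $v\in\CC_{k-1}$ and $d(v,c_k(v))\ge s_k$. Then $d(c_{k-1}(v),c_k(v))<s_k$, and by induction
\begin{equation}\label{eq:check}
d(v,c_k(v))\le2s_k.
\end{equation}
An interval $(a,b]$ is a \emph{$k$-block} if $(a,b)$ does not meet $\CC_k$.

\emph{Levels.} For $k=1,2,\dots$ in turn, call a vertex other than the root \emph{free} if it has received no level smaller than $k$. Give level $k$ to those free vertices $v$ for which $(c_k(v),v)$ contains at least $9s_k$ free vertices. Vertices that never receive a level have level $\infty$. Let $n_k(I)$ be the number of vertices of level greater than $k$ in an interval $I$. For $k\ge1$, every $k$-block $I=(a,b]$ has the following properties.
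\begin{itemize}[leftmargin=*]
\item $n_k(I)\le9s_k$.
\item The vertices of level $k$ in $I$ come after those of higher level.
\item If $a\in\CC_k$ and $I$ contains a vertex of level $k$, then $n_k(I)=9s_k$.
\end{itemize}

\emph{The random tree.} Independently, declare each vertex of finite level $k$ to be a \emph{reset} with probability $1/s_k$. A \emph{$k$-anchor} is an element of $\CC_k$ or a reset of level greater than $k$. A reset $v$ of level $k$ gets a new parent $\alpha(v)$, the last $k$-anchor strictly before $v$, and the edge between them has length $4s_k$. Every other vertex keeps its parent, with an edge of length $1$. By \eqref{eq:check}, the resulting metric $d'$ dominates $d$.

Let $\HH_k$ be the $\sigma$-algebra generated by the resets of level greater than $k$. We claim that, on the event that $a$ is a $k$-anchor and $(a,b]$ contains no reset of level greater than $k$,
\begin{equation}\label{eq:claim}
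\EE\big[d'(a,b)\mid\HH_k\big]\le n_k((a,b])+12s_k\Ind_{\{a\notin\CC_k\}}.
\end{equation}
This is clear for $k=0$. Suppose that it holds for $k-1$. Cutting the interval at the points of $\CC_k$, we may assume that $(a,b]$ is a $k$-block. Let $n=n_k((a,b])$, let $r$ be the number of vertices of level $k$ in the block, and let $\pi=(1-1/s_k)^r$ be the probability that none of them is a reset. Let $G$ be the number of vertices of level $k$ that come after the last reset of level $k$ in the block, with $G=r$ if there is no such reset. Then
\[
\EE\,G=\sum_{i=1}^r(1-1/s_k)^i\le(1-\pi)s_k.
\]
We condition on $\HH_{k-1}$. If the block has no reset of level $k$, the inductive hypothesis bounds the expectation of $d'(a,b)$ by $n+G+3s_k\Ind_{\{a\notin\CC_k\}}$. Otherwise let $v$ be the last one. Then $\alpha(v)=a$, and the inductive hypothesis for $(v,b]$ gives the bound $4s_k+G+3s_k$. Hence
\[
\EE\big[d'(a,b)\mid\HH_k\big]\le\pi\big(n+3s_k\Ind_{\{a\notin\CC_k\}}\big)+8(1-\pi)s_k.
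\]
This is always at most $12s_k$. If $a\in\CC_k$, then either $\pi=1$ or $n=9s_k$, and so it is at most $n$. This proves \eqref{eq:claim}.

We draw two consequences. First, let $k\ge1$, and suppose that $(a,b]$ contains no reset of level greater than $k$ and at most one point of $\CC_k$. Let $a'$ be the last $k$-anchor with $a'\le a$. Applying \eqref{eq:claim} to $(a',a]$ and to $(a',b]$, each of which consists of at most two $k$-blocks, we get
\begin{equation}\label{eq:low}
\EE\big[d'(a,b)\mid\HH_k\big]\le60s_k.
\end{equation}
Second, let $v$ have finite level $j$, and let $a'$ be the last $j$-anchor before $v$. If $v$ is a reset, then $d'(v^-,v)\le4s_j+d'(a',v^-)$. The last term depends only on the resets strictly before $v$, and by \eqref{eq:claim} its expectation is at most $21s_j$. Therefore
\begin{equation}\label{eq:high}
\EE\big[\Ind_{\{v\text{ is a reset}\}}\,d'(v^-,v)\big]\le25.
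\end{equation}

It suffices to prove the upper estimate for $a\le b$, since every path is the union of two paths of this kind. Let $k\ge1$ be least with $s_k>\Delta(a,b)$, so that $s_k\le4(\Delta(a,b)+1)$. Then $(a,b]$ contains at most one point of $\CC_k$, whence $n_k((a,b])\le18s_k$. The expected number of resets of level greater than $k$ in $(a,b]$ is thus at most $5$. For each such reset $v$, remove the edge from $v^-$ to $v$ from the path. We apply \eqref{eq:high} to the removed edges and \eqref{eq:low} to the remaining subpaths, and obtain
\[
\EE\,d'(a,b)\le25\cdot18s_k+6\cdot60s_k.\qedhere
\]
\end{proof}

\begin{Theorem}\label{thm:finite}
If a finite metric space $\NN$ carries a $D$-system, then
\[
\tau(\NN)\le CD^3\log(2D).
\]
\end{Theorem}

\begin{proof}
Rescale so that the least nonzero distance is $1$, and embed $\NN$ isometrically in a normed space. Take the random tree of Theorem~\ref{thm:diam}. Subdivide its edges, labelling the new vertices along straight segments, until adjacent labels are at distance at most $1$. A set and its convex hull have the same diameter, so $\Delta(x,y)$ does not change for $x,y\in\NN$. Now apply Proposition~\ref{prop:length} and use that $d(x,y)\ge1$ for $x\ne y$.
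\end{proof}

\section{Injective Lipschitz spaces and their preduals}\label{sec:main}
\noindent
It remains to pass from trees back to Banach spaces. The following proposition adapts to general separable spaces the averaging argument used in \cite{Charikar,Gartland}. We rely on the following extension theorem \cite{Matousek} (see also \cite{LSch}): a Lipschitz map from a subset of an $\Rea$-tree into a Banach space extends to the whole tree, and its Lipschitz constant increases by at most a universal factor.

\begin{Proposition}\label{prop:factor}
Let $\MM$ be a separable metric space with $\tau(\MM)<\infty$, and let $0\in\NN\subset\MM$. There are operators $A\colon\F(\MM)\to L_1$ and $B\colon L_1\to\F(\NN)$ such that $BA$ is the identity on $\F(\NN)$ and $\|A\|\,\|B\|\le C\tau(\MM)$.
\end{Proposition}

\begin{proof}
Let $\MM_0=\{x_0=0,x_1,x_2,\dots\}$ be a dense subset of $\MM$ whose intersection with $\NN$ is dense in $\NN$. Let $\Omega$ be the set of metrics $\omega\ge d$ on $\MM_0$ that satisfy the four-point condition. It is a closed subset of $\Rea^{\MM_0\times\MM_0}$. For each $n$, take a random tree metric on $\{x_0,\dots,x_n\}$ that dominates $d$ and has expectation at most $2\tau(\MM)d$. By Markov's inequality, the laws of the restrictions of these metrics to any fixed finite set are tight. A diagonal argument and Kolmogorov's extension theorem give a Borel probability $\PP$ on $\Omega$ such that
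\[
\EE\,\omega(x,y)\le2\tau(\MM)\,d(x,y),\qquad x,y\in\MM_0.
\]

For $\omega\in\Omega$, the space $(\MM_0,\omega)$ spans an $\Rea$-tree $T_\omega$, which is the union of the arcs $[x_0,x_n]$. For $n\ge1$, let $J_n$ be the part of $[x_0,x_n]$ not covered by the previous arcs, parametrized by arc length as $(0,l_n(\omega)]$. For $x\in\MM_0$, the arc $[x_0,x]$ meets $J_n$ in an initial segment. The length of this segment and the number $l_n(\omega)$ are expressed by Gromov products, so they depend continuously on $\omega$. Let
\[
W=\{(\omega,n,t)\colon0<t\le l_n(\omega)\},
\]
equipped with the product of $\PP$, counting measure and Lebesgue measure. Let $A\delta(x)$ be the indicator function of the set of those $(\omega,n,t)$ that represent a point of the arc $[x_0,x]$ in $T_\omega$. Then
\[
\|A\delta(x)-A\delta(y)\|_{L_1(W)}=\EE\,\omega(x,y),
\]
so $A$ extends to an operator from $\F(\MM)$ into $L_1(W)$ of norm at most $2\tau(\MM)$.

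The map $\delta\colon(\MM_0\cap\NN,\omega)\to\F(\NN)$ is $1$-Lipschitz, so it has a $C$-Lipschitz extension $e_\omega\colon T_\omega\to\F(\NN)$. Such an extension is determined by its values on $\MM_0$ and at the points of the arcs $\overline{J_n}$ whose parameter is a rational multiple of $l_n(\omega)$. The distances between these points depend continuously on $\omega$. Hence the admissible pairs $(\omega,e_\omega)$ form a closed subset of a Polish space. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Kechris}, we may choose $e_\omega$ to be $\PP$-measurable in $\omega$.

Let $B_\omega\colon L_1(T_\omega)\to\F(\NN)$ be the operator, of norm at most $C$, that sends the indicator function of each subarc $(a,b]$ of $J_n$ to $e_\omega(b)-e_\omega(a)$. Put
\[
Bf=\int_\Omega B_\omega f(\omega,\cdot)\,d\PP(\omega),\qquad f\in L_1(W).
\]
Then $\|B\|\le C$, and $BA\delta(x)=\delta(x)$ for $x\in\MM_0\cap\NN$. Finally, $L_1(W)$ is separable, so it is isometric to a $1$-complemented subspace of $L_1$.
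\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The right-hand inequality follows from Proposition~\ref{prop:system} and Theorem~\ref{thm:finite}.

For the left-hand one, suppose that $\tau(\MM)<\infty$. Let $\NN\subset\MM$ be finite with $0\in\NN$. By Proposition~\ref{prop:factor}, applied to the space $\NN$ itself, the identity of $\Lip_0(\NN)$ factors through the $1$-injective space $L_\infty$ with constant $C\tau(\MM)$. Let $Y$ be a subspace of a Banach space $X$, and let $S\colon Y\to\Lip_0(\MM)$ be an operator. For each such $\NN$, the operator $y\mapsto(Sy)|_\NN$ extends to $S_\NN\colon X\to\Lip_0(\NN)$ with norm at most $C\tau(\MM)\|S\|$. The pointwise limit of the functions $S_\NN x$ along a cofinal ultrafilter on the finite subsets of $\MM$ defines an extension of $S$ with the same bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume \ref{B1}. By Proposition~\ref{prop:factor}, $\F(\MM)$ is isomorphic to a complemented subspace of $L_1$.

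If $\MM$ is purely $1$-unrectifiable, then $\F(\MM)$ has the Radon--Nikod\'ym property \cite[Theorem C]{AGPP}. By the theorem of Lewis and Stegall \cite{LS}, an infinite-dimensional complemented subspace of $L_1$ with this property is isomorphic to $\ell_1$.

Otherwise $\MM$ contains a bi-Lipschitz copy $\NN$ of a compact subset of $\Rea$ of positive measure. Then $\F(\NN)\simeq L_1$ by \cite{Godard}, and $\F(\NN)$ is complemented in $\F(\MM)$ by Proposition~\ref{prop:factor}. Since $L_1$ is isomorphic to its $\ell_1$-sum, Pe\l czy\'nski's decomposition method gives $\F(\MM)\simeq L_1$. This proves \ref{B2} and the last assertion.

Next, \ref{B2} implies \ref{B3} because $L_\infty\simeq\ell_\infty$, and \ref{B3} implies \ref{B4} because $\ell_\infty$ is injective. Finally, \ref{B4} means that $\Lip_0(\MM)$ is injective, so it implies \ref{B1} by Theorem~\ref{thm:A}.
\end{proof}

\section{Applications to subsets and to finitely representable spaces}\label{sec:appl}
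\noindent
Injectivity is not inherited by quotients, and $\ell_1$ has many subspaces that are not isomorphic to it. The constant $\tau$, on the other hand, passes to subsets and depends only on finite configurations. We record two consequences of this.

\begin{Corollary}
Let $\MM$ be a separable metric space with $\Lip_0(\MM)\simeq\ell_\infty$, and let $\NN$ be an infinite subset of $\MM$.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item $\F(\NN)$ is complemented in $\F(\MM)$, and is isomorphic to $\ell_1$ or to $L_1$.
\item If $\F(\MM)\simeq\ell_1$, then $\F(\NN)\simeq\ell_1$.
\item Every Lipschitz map from $\NN$ into a Banach space extends to a Lipschitz map on $\MM$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Theorem~\ref{thm:A}, $\tau(\NN)\le\tau(\MM)<\infty$. Take the base point in $\NN$. Part (i) follows from Proposition~\ref{prop:factor} and from Theorem~\ref{thm:B} applied to the completion of $\NN$. Part (ii) follows because $L_1$ does not embed in $\ell_1$. For (iii), compose $BA\delta\colon\MM\to\F(\NN)$ with the linearization of the given map, translated so that it vanishes at the base point.
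\end{proof}

\begin{Corollary}
Suppose that $\Lip_0(\MM)$ is injective, and that all the finite subsets of a metric space $\MM'$ embed into $\MM$ with uniformly bounded distortion. Then $\Lip_0(\MM')$ is injective. If $\MM'$ is also infinite and separable, then $\F(\MM')$ is isomorphic to $\ell_1$ or to $L_1$. This applies to every subset of a tangent space or of an asymptotic cone of $\MM$.
\end{Corollary}

\begin{proof}
If the distortions are at most $L$, then $\tau(\MM')\le L\,\tau(\MM)$. Apply Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{proof}

\begin{Remark}
By Theorem~\ref{thm:A}, stochastic embeddability into trees is preserved by arbitrary linear isomorphisms between Lipschitz spaces. For example, $\MM$ has this property if and only if the bounded metric space $\mathcal B(\MM)$ constructed in \cite{AACD} has it.
\end{Remark}

\begin{Remark}
We leave two questions open. The first is whether $\tau(\MM)\le C\lambda(\MM)$; we have no reason to believe that the exponent $3$ in Theorem~\ref{thm:A} is optimal. The second is whether the mere embeddability of $\F(\MM)$ into an $L_1$-space already forces $\tau(\MM)<\infty$. Our argument uses the projection only once, in Section~\ref{sec:cuts}, where it serves to attach a point to each cut.
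\end{Remark}

\end{document}
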